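\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\theoremstyle{definition}
\newtheorem{prg}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{exa}[lma]{Example}

\newcommand{\Ca}{C^*}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ima}{Im}

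\begin{document}
\title{Recovering a $\Ca$-algebra from its abstract unitary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Dye's theorem on unitary groups of factors to all $\Ca$-algebras whose irreducible representations have dimension at least three. Every abstract isomorphism between the unitary groups of two such algebras is, up to a central factor, the restriction of a real-linear $^*$-isomorphism. In particular, an infinite-dimensional simple $\Ca$-algebra is determined among such algebras, up to passing to its opposite, by its unitary group without topology. We prove the same for its automorphism group. No separability, nuclearity or regularity is assumed, and there need not be any projections. The main step uses unitaries supported in small hereditary subalgebras to compute the distance from an automorphism to the identity, up to a universal constant, from the group law.
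\end{abstract}
\maketitle

\section{Introduction}

A theorem of Dye \cite{Dye} says that two von Neumann factors, not of type $\mathrm{I}_{2n}$, are linearly or conjugate-linearly $^*$-isomorphic as soon as their unitary groups are isomorphic as abstract groups. The corresponding problem for simple unital $\Ca$-algebras was taken up by Al-Rawashdeh, Booth and Giordano \cite{ABG}, who solved it for Kirchberg algebras in the UCT class. For simple unital AH algebras with slow dimension growth and real rank zero, they recovered the ordered $\mathrm{K}_0$-group from the abstract unitary group, and the algebra from the topological one. (See \cite{GS} for parallel results on invertible elements.) Other work starts from maps that respect some analytic structure, such as isometries \cite{HM} or continuous homomorphisms \cite{Sak,Sar}. Closest to our methods is the work of Chand and Robert \cite{CR}, which follows that of Dowerk and Thom \cite{DT}. They obtain automatic continuity for special unitary groups under regularity assumptions that bound the length of sums of commutators. As far as we know, the problem has remained open for general simple $\Ca$-algebras.

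The arguments of \cite{Dye} and \cite{ABG} begin with the involutions $1-2p$, so they need a good supply of projections. A way of doing without projections appears in Cantier's unitary Cuntz semigroup \cite{Can}. There, a unitary in a corner is replaced by a pair $(a,u)$, where $a$ is positive and $u$ is a unitary of $\her(a)^\sim$. Such pairs are moved by partial isometries of the bidual and are added by placing them in orthogonal position. In Proposition \ref{prop:rotation} we apply similar operations to the unitaries themselves, instead of their $\mathrm{K}_1$-classes.

Let us say that a $\Ca$-algebra has \emph{no small representations} if all its irreducible representations have dimension at least three. This holds for every simple $\Ca$-algebra except $\C$ and $M_2$.

\begin{thm}\label{thm:A}
Let $A$ and $B$ be $\Ca$-algebras with no small representations and let $\varphi:\UU(A)\longrightarrow\UU(B)$ be an isomorphism of abstract groups. There is a unique real-linear $^*$-isomorphism $\theta:A\longrightarrow B$ such that
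\[
\varphi(u)=\chi(u)\theta(u)\qquad (u\in\UU(A))
\]
for some homomorphism $\chi$ from $\UU(A)$ to the center of $\UU(B)$. The same holds with $\UU_0$ in place of $\UU$.

In particular, if $A$ and $B$ are also simple, then $\UU(A)\simeq\UU(B)$ if and only if $A\simeq B$ or $A\simeq B^{op}$.
\end{thm}

The theorem fails if representations of dimension one or two are allowed. Our method also applies to automorphism groups, where it gives a noncommutative counterpart of the reconstruction theorems of Whittaker \cite{Whi} and Rubin \cite{Rub} for homeomorphism groups.

\begin{thm}\label{thm:B}
Let $A$ and $B$ be simple $\Ca$-algebras other than $\C$ and $M_2$. Every isomorphism of abstract groups $\Aut(A)\longrightarrow\Aut(B)$ is conjugation by a unique linear or conjugate-linear $^*$-isomorphism $A\longrightarrow B$. The same holds for the groups of approximately inner automorphisms.
\end{thm}

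Both results rest on one estimate. Given an automorphism $\alpha\neq\id$, let $\nu(\alpha)$ be the least $n$ such that the products of at most $n$ conjugates of $\alpha^{\pm1}$ contain a nontrivial subgroup. We show in Theorem \ref{thm:norm} that
\[
1\leq \nu(\alpha)\,\Vert\alpha-\id\Vert\leq 230.
\]
The idea of describing a topology through products of conjugates goes back to van der Waerden \cite{vdW}, and is central to \cite{DT,CR}. We ask these products to contain just one nontrivial subgroup, which may live in an arbitrarily small hereditary subalgebra. For this reason, no regularity of the algebra is needed.

Section \ref{sec:prelim} gathers notation and standard tools. In Section \ref{sec:norm} we prove the estimate. In Section \ref{sec:impl} we differentiate a group isomorphism and show that it comes from an isomorphism of algebras. Section \ref{sec:rel} contains the proofs of the two theorems, their consequences for other invariants, and examples on the hypotheses.

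\section{Preliminaries}\label{sec:prelim}

\subsection{Unitaries and automorphisms}

\begin{prg}\textbf{(Notation.)}
Let $A$ be a $\Ca$-algebra and $A^\sim$ its forced unitization. We write $\UU(A)$ for the group of unitaries of $A^\sim$ that lie in $1+A$. This is the usual unitary group when $A$ is unital. We write $\fu(A)$ for the real Lie algebra of skew-adjoint elements of $A$, and $\UU_0(A)$ for the group generated by the elements $e^h$ with $h\in\fu(A)$. Brackets always denote additive commutators, $\ad x:=[x,\,\cdot\,]$, and $Z(A)$ is the center of $A$.

Elements of $\Aut(A)$ are complex-linear. The function $\ell(\alpha):=\Vert\alpha-\id\Vert$ is subadditive and invariant under conjugation and inversion, and $\Vert\alpha-\beta\Vert=\ell(\beta^{-1}\alpha)$. The group $\Aut(A)$ is complete for this metric.

If $h$ is skew-adjoint, then the operators $e^{t\ad h}$ are isometries. Hence
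\begin{equation}\label{eq:ker}
\ker(\ad h)^2=\ker(\ad h).
\end{equation}
\end{prg}

\begin{prg}\textbf{(Real isomorphisms.)}\label{prg:real}
A \emph{real isomorphism} $\theta:A\longrightarrow B$ is a real-linear multiplicative bijection that preserves adjoints. It acts on $\UU(A)$ by $1+a\longmapsto 1+\theta(a)$. It also extends to the multiplier algebras, where $\theta(i1)=i(2e-1)$ for a central projection $e$. Thus $\theta$ is the direct sum of a linear and a conjugate-linear $^*$-isomorphism, and only one summand occurs if $A$ is simple. Composition with the adjoint identifies conjugate-linear $^*$-isomorphisms $A\longrightarrow B$ with $^*$-isomorphisms $A\longrightarrow B^{op}$.
\end{prg}

\begin{dfn}
A subgroup of $\Aut(A)$ is \emph{ample} if it contains $\Ad e^h$ for every $h\in\fu(A)$.
\end{dfn}

\subsection{Hereditary subalgebras and minimal projections}
We refer to \cite{Ped} for the bidual, Kadison's transitivity theorem and derivations. We let $A^{**}$ act on the universal Hilbert space, and we extend automorphisms and representations of $A$ normally to $A^{**}$.

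\begin{prg}\textbf{(Standard maps.)}\label{prg:standard}
For $c\in A_+$, put $\her(c):=\overline{cAc}$ and let $p_c\in A^{**}$ be the support projection of $c$. Let $x\in A$ satisfy $\her(x^*x)=\her(c)$, and let $x=\sigma\vert x\vert$ be its polar decomposition. Then $\sigma^*\sigma=p_c$ and $\sigma\her(c)\subseteq A$, and $a\longmapsto\sigma a\sigma^*$ is an isomorphism of $\her(c)$ onto $\her(xx^*)$. These are the \emph{standard maps} of \cite{Can}. In that paper they are supplied by stable rank one. We shall construct the one we need directly.
\end{prg}

\begin{prg}\textbf{(The atomic part.)}
The type I factor summands of $A^{**}$ are the algebras $\BB(K)$, one for each equivalence class of irreducible representations $(\pi,K)$. Their product is the \emph{atomic part} $A^{**}_{at}$, and $A$ embeds in it as a weak$^*$-dense subalgebra. The minimal projections of $A^{**}$ are the rank-one projections of these summands, that is, the supports of pure states. If pure states $\rho,\rho'$ have supports $p,q$, then $\Vert\rho-\rho'\Vert=2(1-\Vert qp\Vert^2)^{1/2}$.
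\end{prg}

The next lemma is a form of excision; see \cite{AAP}.

\begin{lma}\label{lma:excision}
Let $p\in A^{**}$ be a minimal projection. There is a decreasing net $(e_\lambda)$ of positive contractions of $A$ that converges strongly to $p$. For any such net and any $x\in A^\sim$, we have $\Vert xe_\lambda\Vert\to\Vert xp\Vert$.
\end{lma}

\begin{proof}
By transitivity, there is a positive contraction $a\in A$ with $ap=p$. Since minimal projections are closed, there is a net $(u_\lambda)$ in $A_+$ that increases to $1-p$. Take $e_\lambda:=a(1-u_\lambda)a$.

For any net as in the statement, $e_\lambda p=p$, and so $\Vert xp\Vert^2\leq\Vert xe_\lambda\Vert^2\leq\Vert xe_\lambda x^*\Vert$. The elements $xe_\lambda x^*$ define a decreasing net of continuous functions on the compact quasi-state space of $A$. By compactness, their maxima converge to the supremum of the limit function, which is $\Vert xpx^*\Vert$.
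\end{proof}

\subsection{Commutators}
The first two parts of the following lemma are classical arguments of Herstein \cite{Her}.

\begin{lma}\label{lma:comm}
Let $A$ be a $\Ca$-algebra.

(i) A $\Ca$-subalgebra $T$ with $[T,A]\subseteq T$ contains the closed ideal of $A$ generated by $[T,T]$.

(ii) If $A$ is simple, then every closed Lie ideal of $\fu(A)$ that is not contained in $Z(A)$ contains $[\fu(A),\fu(A)]$.

(iii) If $A$ has no small representations, then the elements $[h,[h',h'']]$, for $h,h',h''\in\fu(A)$, generate $A$ as a closed real algebra.
\end{lma}

\begin{proof}
(i) For $a,b\in T$ and $x,y\in A$, we have $[a,b]x=[a,bx]-b[a,x]\in T$, and then $y[a,b]x=[y,[a,b]x]+[a,b]xy\in T$.

(ii) Let $\fa$ be such a Lie ideal. Put $L:=\fa+i\fa$ and $T:=\{x\in A\mid [x,A]\subseteq L\}$. The identity $[xy,a]=[x,ya]+[y,ax]$ shows that $T$ is a $\Ca$-subalgebra, and $[T,A]\subseteq L\subseteq T$. If $T$ were commutative, then $(\ad h)^2=0$ for all $h\in\fa$, and $\fa$ would be central by \eqref{eq:ker}. So $T=A$ by (i), and the claim follows.

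(iii) Let $R$ be the closed real algebra in question, and let $\iota:C_0((0,1],M_3)\longrightarrow A$ be any $^*$-homomorphism. Since $\mathfrak{su}(3)$ is perfect and real functions have cube roots, $R$ contains $\iota(f\otimes k)$ for all real $f$ and all $k\in\mathfrak{su}(3)$. The real algebra generated by $\mathfrak{su}(3)$ contains the elements $e_{jl}-e_{lj}$ and $\diag(i,-i,0)\diag(0,i,-i)^2=ie_{22}$, so it is $M_3$. Thus $R$ contains the image of $\iota$.

Let $T\subseteq R$ be the $\Ca$-algebra generated by all these images. It is invariant under inner automorphisms, whence $[T,A]\subseteq T$. The cone over $M_3$ is generated as a closed ideal by its commutators, so (i) shows that $T$ is an ideal. Suppose that $A/T\neq0$. Glimm's lemma \cite[Proposition 4.10]{KR} gives a nonzero $^*$-homomorphism from the cone over $M_3$ to $A/T$. It lifts to $A$, since the cone is projective \cite[Theorem 10.2.1]{Lor}. This contradicts the definition of $T$.
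\end{proof}

\section{Recovering the norm from the group law}\label{sec:norm}

Throughout this section, $A$ has no small representations and $G$ is an ample subgroup of $\Aut(A)$.

\subsection{The invariant \texorpdfstring{$\nu$}{nu}}

\begin{dfn}
For $\alpha\in G$, let $C_n(\alpha)$ be the set of products of at most $n$ elements that are conjugate in $G$ to $\alpha$ or $\alpha^{-1}$. We define $\nu_G(\alpha)$ as the least $n$ such that $C_n(\alpha)$ contains a nontrivial subgroup of $G$. If there is no such $n$, we set $\nu_G(\alpha):=\infty$.
\end{dfn}

Clearly $\nu_G$ depends only on the abstract group $G$. We shall use repeatedly that
\begin{equation}\label{eq:double}
\beta\in C_n(\alpha),\ h\in\fu(A)\quad\Longrightarrow\quad \Ad\big(\beta(e^h)e^{-h}\big)=\beta\,(\Ad e^h)\,\beta^{-1}(\Ad e^{h})^{-1}\in C_{2n}(\alpha).
\end{equation}

\begin{lma}\label{lma:lower}
If $C_n(\alpha)$ contains a nontrivial subgroup, then $n\,\ell(\alpha)\geq1$.
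\end{lma}

\begin{proof}
Suppose that $s:=n\,\ell(\alpha)<1$ and that all powers of $\beta$ lie in $C_n(\alpha)$. The operators $S_m:=\frac1m\sum_{j=0}^{m-1}\beta^j$ satisfy $\Vert S_m-\id\Vert\leq s$, so they are invertible with $\Vert S_m^{-1}\Vert\leq(1-s)^{-1}$. Since $(\beta-\id)S_m=(\beta^m-\id)/m$ tends to $0$, we get $\beta=\id$.
\end{proof}

\subsection{Making room}
For the reverse inequality we use unitaries $\alpha(w)w^*$ with $w\in\UU(\her(d))$. We need a copy of $\her(d)$ that is exactly orthogonal to both $d$ and $\alpha(d)$. The proof below is an explicit form of Akemann's result \cite{Ake} that two closed projections at a positive angle have a closed supremum.

\begin{lma}\label{lma:room}
Let $\alpha\in\Aut(A)$ and let $p\in A^{**}$ be a minimal projection with $\alpha(p)\neq p$. There are $z\in A$, $\kappa>0$ and a net $(d_j)$ of positive contractions of $A$, converging strongly to $p$, such that
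\[
d_jz=\alpha(d_j)z=0\qquad\text{and}\qquad \Vert zd_j\zeta\Vert\geq\kappa\Vert d_j\zeta\Vert
\]
for every $j$ and every vector $\zeta$.
\end{lma}

\begin{proof}
Put $q:=\alpha(p)$. Then $\Vert qp\Vert<1$, so we can choose $t,r>0$ with $\Vert qp\Vert<t<r^2<1$. Let $(e_\lambda)$ be as in Lemma \ref{lma:excision}. The net $(\alpha(e_\lambda))$ decreases to $q$ and $p$ has rank one, so $\Vert\alpha(e_\mu)^{1/2}p\Vert<t$ for some $\mu$. For $\lambda\geq\mu$ we have $\alpha(e_\lambda)^2\leq\alpha(e_\mu)$. Lemma \ref{lma:excision} now gives
\[
\Vert\alpha(e_\lambda)e_\lambda\Vert\leq\Vert\alpha(e_\mu)^{1/2}e_\lambda\Vert<t
\]
for all large $\lambda$. For these $\lambda$, set $e:=g(e_\lambda)$ and $f:=\alpha(e)$, where $g(s):=s/\max(s,r)$. Then $\Vert fe\Vert\leq t/r^2<1$, and we define
\begin{equation}\label{eq:y}
y_\lambda:=(1-e)(1-fe)^{-1}(1-f)=(1-f)(1-ef)^{-1}(1-e)\in A^\sim.
\end{equation}
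To check the equality, suppose first that $1-e$ and $1-f$ are invertible. Then both sides have inverse $(1-e)^{-1}+(1-f)^{-1}-1$. In general, replace $e,f$ by $se,sf$ and let $s$ increase to $1$.

The Neumann series in \eqref{eq:y} converge uniformly in $\lambda$. Hence $y_\lambda$ converges strongly to $(1-p)(1-qp)^{-1}(1-q)$. Let $(\pi,K)$ be an irreducible representation with $\pi(p)\neq0$. As $\dim K\geq3$, some nonzero vector of $K$ is killed by $\pi(p)$ and $\pi(q)$, and the limit fixes this vector. We can therefore fix $\lambda$ such that $y:=y_\lambda$ satisfies $\pi(y)\neq0$.

Put $D:=\her((e_\lambda-r)_+)$. Since $g=1$ on $[r,1]$, the two expressions in \eqref{eq:y} show that $Dy=\alpha(D)y=0$. Since $e_\lambda p=p$, the projection $p$ belongs to $D^{**}$. Lemma \ref{lma:excision} provides positive contractions $c_j\in D$ that decrease to $p$. Put $d_j:=(2c_j-1)_+\in D$. These elements also converge strongly to $p$.

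Let $\xi$ span the range of $\pi(p)$. By transitivity, there are $b,b'\in A$ with $\pi(b'yb)\xi=\xi$. Put $z:=yb$. Then $d_jz=\alpha(d_j)z=0$ and $(1-b'z)p=0$. By Lemma \ref{lma:excision}, we may pass to a tail on which $\Vert(1-b'z)c_j\Vert\leq1/4$. Every vector $d_j\zeta$ can be written as $c_j\zeta'$ with $\Vert\zeta'\Vert\leq2\Vert d_j\zeta\Vert$. Thus $\Vert(1-b'z)d_j\zeta\Vert\leq\frac12\Vert d_j\zeta\Vert$, and $\kappa:=(2\Vert b'\Vert)^{-1}$ works.
\end{proof}

\subsection{Local rotations}
We now place a spectral piece of a local unitary next to an orthogonal copy of its support. The result is an exact model in $2\times2$ matrices over a commutative algebra.

\begin{prop}\label{prop:rotation}
Let $\alpha\in G$, let $0<\epsilon<\ell(\alpha)$ and put $\eta:=\epsilon/17$. There are $\beta\in C_2(\alpha)$, a nonempty locally compact set $V\subseteq\{e^{-i\gamma}\mid\eta<\gamma\leq\pi/3\}$ and an injective $^*$-homomorphism $\iota:C_0(V,M_2)\longrightarrow A$ such that
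\[
\beta(\iota(F))=\iota(mFm^*)\qquad(F\in C_0(V,M_2)),
\]
where $m(\lambda):=\diag(\lambda,1)$.
\end{prop}

\begin{proof}
There is a self-adjoint contraction $a\in A$ with $\Vert\alpha(a)-a\Vert>\epsilon/2$. Hence there is a pure state $\rho$ with $\Vert\rho-\rho\circ\alpha^{-1}\Vert=\Vert\rho\circ\alpha-\rho\Vert>\epsilon/2$. Let $p$ be its support, and put $q:=\alpha(p)$ and $t:=\Vert qp\Vert$. Then $(1-t^2)^{1/2}>\epsilon/4$.

In the direct sum of the irreducible representations, one from each class, the ranges of $p$ and $q$ span a plane. On this plane, $e^{iq/2}e^{-ip/2}$ has determinant $1$ and trace $2-4\sin^2(1/4)(1-t^2)$. So its eigenvalues are $e^{\pm i\omega}$, where $0<\omega\leq 1/2$ and
\[
\sin\omega\geq\sin(\omega/2)=\sin(1/4)(1-t^2)^{1/2}>\eta.
\]
Take $z,\kappa$ and $(d_j)$ from Lemma \ref{lma:room}. The unitaries $e^{i\alpha(d_j)/2}e^{-id_j/2}$ converge strongly to $e^{iq/2}e^{-ip/2}$. We can thus fix $d:=d_j$ such that the imaginary part of
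\[
v:=e^{i\alpha(d)/2}e^{-id/2}
\]
takes a value below $-\eta$ in some vector state. Then $V:=\{\lambda\in\spec(v)\mid\Ima\lambda<-\eta\}$ is a nonempty open subset of $\spec(v)$. It lies in the required arc because $\Vert v-1\Vert\leq1$. By \eqref{eq:double}, the automorphism $\beta:=\Ad v$ belongs to $C_2(\alpha)$.

Put $c:=(-\Ima v-\eta)_+\in A$. Functional calculus embeds $C_0(V)$ in $\her(c)$. Let $\zeta$ be a vector in the range of $c$. Since $\sin(\alpha(d)/2)\geq0$, we have
\[
-\eta\Vert\zeta\Vert^2\geq\Ima\langle v\zeta,\zeta\rangle\geq\Ima\langle e^{i\alpha(d)/2}\zeta,\zeta\rangle-\Vert(e^{-id/2}-1)\zeta\Vert\,\Vert\zeta\Vert\geq-\tfrac12\Vert d\zeta\Vert\,\Vert\zeta\Vert.
\]
So $\Vert d\zeta\Vert\geq2\eta\Vert\zeta\Vert$. It follows that $x:=zdc$ satisfies $(2\eta\kappa)^2c^2\leq x^*x\leq\Vert z\Vert^2c^2$, and hence $\her(x^*x)=\her(c)$.

Let $\sigma$ be the partial isometry of the associated standard map; see \ref{prg:standard}. From $dz=\alpha(d)z=0$ we get $vz=z$, and therefore $v\sigma=\sigma$. As $c$ is a function of $v$ that vanishes at $1$, this gives $c\sigma=0$, that is, $p_c\sigma=0$. Consequently,
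\[
\iota(F):=F_{11}(v)+F_{12}(v)\sigma^*+\sigma F_{21}(v)+\sigma F_{22}(v)\sigma^*
\]
defines an injective $^*$-homomorphism from $C_0(V,M_2)$ to $A$. The equality $v\sigma=\sigma$ yields $v\iota(F)v^*=\iota(mFm^*)$.
\end{proof}

\subsection{Automatic continuity}

\begin{thm}\label{thm:norm}
Let $A$ be a $\Ca$-algebra with no small representations and let $G\subseteq\Aut(A)$ be ample. For every $\alpha\in G$ other than $\id$, we have
\[
1\leq\nu_G(\alpha)\,\ell(\alpha)\leq230.
\]
\end{thm}

\begin{proof}
The first inequality is Lemma \ref{lma:lower}. For the second, let $0<\epsilon<\ell(\alpha)$ and take $\eta,\beta,V,\iota$ from Proposition \ref{prop:rotation}. We identify $C_0(V,M_2)$ with its image under $\iota$.

Put $J:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $\lambda=e^{-i\gamma}\in V$ and $s\in\R$, the matrix $m(\lambda)e^{sJ}m(\lambda)^*e^{-sJ}$ lies in $\mathrm{SU}(2)$ and has trace
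\begin{equation}\label{eq:trace}
2-4\sin^2(s)\sin^2(\gamma/2).
\end{equation}
Let $N:=\lceil\pi/(2\eta)\rceil$, so that $\pi/(2N)<\gamma$ on $V$. Choose a nonempty relatively compact open set $W\subseteq V$ and a function $s\in C_c(V,\R)$ such that
\[
s(e^{-i\gamma})=\arcsin\frac{\sin(\pi/(4N))}{\sin(\gamma/2)}\qquad\text{on }W.
\]
By \eqref{eq:trace}, the function $\beta(e^{sJ})e^{-sJ}$ has eigenvalues $e^{\pm i\pi/(2N)}$ at each point of $W$. Its $N$th power $r$ therefore has eigenvalues $\pm i$ on $W$. By \eqref{eq:double}, $\Ad r\in C_{4N}(\alpha)$.

Choose $h_0\in C_0(W,\mathfrak{su}(2))$ that does not commute with $r$, and put $h:=h_0-rh_0r^*\neq0$. Since $r^2=-1$ on $W$, we have $rhr^*=-h$. Thus $re^{th}r^*e^{-th}=e^{-2th}$, and \eqref{eq:double} gives
\[
\{\Ad e^{th}\mid t\in\R\}\subseteq C_{8N}(\alpha).
\]
This subgroup is nontrivial, since a nonzero traceless function is not central in $C_0(V,M_2)$. As $\epsilon<2$, we obtain $\epsilon\,\nu_G(\alpha)\leq8N\epsilon\leq68\pi+8\epsilon<230$. Now let $\epsilon$ increase to $\ell(\alpha)$.
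\end{proof}

\begin{cor}\label{cor:lip}
Let $A$ and $B$ have no small representations and let $\psi:G\longrightarrow H$ be a group isomorphism between ample subgroups of $\Aut(A)$ and $\Aut(B)$. Then $\psi$ and $\psi^{-1}$ are Lipschitz for the norm metrics, with constant $230$.
\end{cor}

\begin{proof}
For $\alpha\neq\id$, we have $\ell(\psi(\alpha))\leq230/\nu_H(\psi(\alpha))=230/\nu_G(\alpha)\leq230\,\ell(\alpha)$. The same applies to $\psi^{-1}$.
\end{proof}

\section{Implementing group isomorphisms}\label{sec:impl}

In this section we fix $A$, $B$ and $\psi:G\longrightarrow H$ as in Corollary \ref{cor:lip}. We also assume one of the following:
\begin{itemize}
\item[(I)] $G\subseteq\Ad\UU(A)$ and $H\subseteq\Ad\UU(B)$;
\item[(S)] $A$ and $B$ are simple.
\end{itemize}

\subsection{Passing to Lie algebras}
By Corollary \ref{cor:lip}, $\psi$ extends to a bi-Lipschitz isomorphism between the norm closures $\overline G$ and $\overline H$. Let $\mathfrak{g}$ be the set of bounded $^*$-derivations $\delta$ of $A$ such that $e^{t\delta}\in\overline G$ for all $t\in\R$, and define $\mathfrak{h}$ likewise. These sets contain $\ad\fu(A)$ and $\ad\fu(B)$, respectively.

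A norm-continuous one-parameter group of automorphisms has a bounded generator. Hence the equation $\psi(e^{t\delta})=e^{t\Phi(\delta)}$ defines a homogeneous bijection $\Phi:\mathfrak{g}\longrightarrow\mathfrak{h}$. The norm-convergent formulas
\[
e^{\delta+\delta'}=\lim_n\big(e^{\delta/n}e^{\delta'/n}\big)^n,\qquad e^{[\delta,\delta']}=\lim_n\big(e^{\delta/n}e^{\delta'/n}e^{-\delta/n}e^{-\delta'/n}\big)^{n^2}
\]
show that $\mathfrak{g}$ and $\mathfrak{h}$ are real Lie algebras and that $\Phi$ is a Lie isomorphism. The Lipschitz bounds imply that $\Phi$ and $\Phi^{-1}$ are bounded. Moreover,
\begin{equation}\label{eq:equiv}
\Phi(\alpha\delta\alpha^{-1})=\psi(\alpha)\Phi(\delta)\psi(\alpha)^{-1}\qquad(\alpha\in G,\ \delta\in\mathfrak{g}).
\end{equation}
We do not know yet that $\Phi$ preserves inner derivations, so we introduce
\[
\fa:=\{h\in\fu(A)\mid\Phi(\ad h)\in\ad\fu(B)\},\qquad \fb:=\{k\in\fu(B)\mid\Phi^{-1}(\ad k)\in\ad\fu(A)\}.
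\]
The identity $[\delta,\ad h]=\ad\delta(h)$ shows that these are Lie ideals of $\fu(A)$ and $\fu(B)$.

\begin{lma}\label{lma:dense}
The norm closure of $\fa$ contains $[\fu(A),\fu(A)]$, and the norm closure of $\fb$ contains $[\fu(B),\fu(B)]$.
\end{lma}

\begin{proof}
By symmetry, it is enough to treat $\fa$.

Assume (I). Let $h,h'\in\fu(A)$, put $u:=e^{th'}$ and $\delta:=\Phi(\ad h)$, and write $\psi(\Ad u)=\Ad v$ with $v\in\UU(B)$. By \eqref{eq:equiv},
\[
\Phi(\ad(uhu^*-h))=(\Ad v)\,\delta\,(\Ad v^*)-\delta=\ad(v\delta(v^*)),
\]
and $v\delta(v^*)\in\fu(B)$. So $uhu^*-h\in\fa$. Differentiating at $t=0$, we get $[h',h]\in\overline{\fa}$.

Assume (S). Choose a noncentral $k\in\fu(B)$ and put $\delta:=\Phi^{-1}(\ad k)\neq0$. For $h\in\fu(A)$, the derivation $\Phi(\ad\delta(h))=[\ad k,\Phi(\ad h)]$ lies in $\ad\fu(B)$, so $\delta(h)\in\fa$. Pick $h$ with $\delta(h)\neq0$. If $\delta(h)$ were central, then $A$ would be unital and $\delta(h)$ a nonzero scalar. We would get $e^{t\delta}(h)=h+t\delta(h)$, which is unbounded in $t$. Thus $\fa$ is not central, and Lemma \ref{lma:comm}(ii) applies to $\overline{\fa}$.
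\end{proof}

\subsection{Passing to the biduals}
Write $M:=A^{**}$ and $N:=B^{**}$. The Lie algebra $\fp(M):=\fu(M)/\fu(Z(M))$ is a dual Banach space, and its bracket is separately weak$^*$-continuous. Its center is trivial by \eqref{eq:ker}. The same holds for $\fp(N)$.

By the Kadison--Sakai theorem \cite[\S 8.6]{Ped}, every bounded $^*$-derivation $\delta$ of $B$ is the restriction of $\ad k$ for some $k\in\fu(N)$ with $\Vert k\Vert\leq\Vert\delta\Vert$. The class of $k$ in $\fp(N)$ is unique. We use this to regard $\mathfrak{h}$ as a Lie subalgebra of $\fp(N)$, and $\mathfrak{g}$ as a Lie subalgebra of $\fp(M)$.

\begin{prop}\label{prop:bidual}
There is a Lie isomorphism $\Theta:\fp(M)\longrightarrow\fp(N)$, which is a homeomorphism for the norm and weak$^*$ topologies, such that $\Theta=\Phi$ on $\ad\fu(A)$ and $\Theta^{-1}=\Phi^{-1}$ on $\ad\fu(B)$.
\end{prop}

\begin{proof}
By Lemma \ref{lma:dense}, the weak$^*$ closure of $\fb$ contains $[\fu(N),\fu(N)]$. Hence it contains the skew-adjoint commutators $k-uku^*=[u^*,uk]$, for $k\in\fu(N)$ and $u\in N$ unitary. By Dixmier's approximation theorem, the closed convex hull of the unitary orbit of $k$ meets $Z(N)$. So the image of $\fb$ is weak$^*$-dense in $\fp(N)$. Likewise, the image of $\fa$ is weak$^*$-dense in $\fp(M)$.

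The bounded map $h\longmapsto\Phi(\ad h)$ from $\fu(A)$ to the dual space $\fp(N)$ has a weak$^*$-continuous linear extension to $\fu(A)^{**}=\fu(M)$. By separate continuity, this extension preserves brackets. Its range contains the image of $\fb$, so it is weak$^*$-dense. It therefore sends $\fu(Z(M))$ into the center of $\fp(N)$, which is trivial. We obtain a bounded weak$^*$-continuous Lie homomorphism $\Theta:\fp(M)\longrightarrow\fp(N)$.

In the same way, $\Phi^{-1}$ gives $\Theta':\fp(N)\longrightarrow\fp(M)$. The maps $\Theta'\Theta$ and $\Theta\Theta'$ fix the images of $\fa$ and $\fb$ pointwise. By density, $\Theta'=\Theta^{-1}$.
\end{proof}

Descriptions of Lie isomorphisms between von Neumann algebras are classical; see for instance \cite{Mie}. We need a version modulo centers, and only on the atomic parts, so we include a proof. We extend $\Theta$ complex-linearly to an adjoint-preserving Lie isomorphism $M/Z(M)\longrightarrow N/Z(N)$, and we write $\dot x$ for the class of $x$.

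\begin{lma}\label{lma:rankone}
Let $x\in M$ be self-adjoint. Then $\dot x=\pm\dot p$ for some minimal projection $p$ if and only if the operator $D:=\ad\dot x$ on $M/Z(M)$ satisfies the following:

(i) $D^3=D\neq0$.

(ii) If $D\dot y=\dot y$, then $[\dot y,[\dot y,M/Z(M)]]\subseteq\C\dot y$.
\end{lma}

\begin{proof}
Let $x=\pm p$. Then (i) is clear. If $D\dot y=\dot y$, then $\dot y$ is represented by $[x,y]$, which lies in $pM(1-p)$ or in $(1-p)Mp$. This element has square zero and rank at most one, which gives (ii).

Conversely, put $T:=\ad x$ on $M$. By (i), $T^3-T$ has central range, so $T^4=T^2$. By \eqref{eq:ker}, $T^3=T$. Thus $M$ is the sum of the eigenspaces $E_{-1},E_0,E_1$ of $T$. We have $E_{-1}=E_1^*\neq0$ and $E_jE_l\subseteq E_{j+l}$, where $E_n:=0$ for $\vert n\vert>1$.

Let $y\in E_1$ be nonzero. Then $y^2=0$ and $yMy\subseteq E_1$. Since $[y,[y,a]]=-2yay$, condition (ii) gives $yMy\subseteq(\C y+Z(M))\cap E_1=\C y$. So $y$ is a rank-one operator in a summand $\BB(K)$ of $M$. As $E_1$ is a linear space, this summand is the same for all $y$. Hence the component of $x$ outside $\BB(K)$ is central. Any two spectral values of its component in $\BB(K)$ differ by $0$ or $\pm1$, so this component is a scalar plus a projection $q$. All nonzero elements of $E_1=q\BB(K)(1_K-q)$ have rank one. It follows that $q$ or $1_K-q$ has rank one.
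\end{proof}

\begin{prop}\label{prop:atomic}
There is a real isomorphism $\theta:M_{at}\longrightarrow N_{at}$ such that, for every $h\in\fu(M)$, the atomic part of $\Theta(\dot h)$ equals $\theta(h_{at})$ modulo the center.
\end{prop}

\begin{proof}
For a summand $\BB(K)$, let $P(K)$ be its set of rank-one projections. It is connected, and $p\longmapsto\dot p$ is injective on it. The sets $\{\dot p\mid p\in P(K)\}$ and $\{-\dot p\mid p\in P(K)\}$, as $K$ varies, are at mutual distance at least $1/2$. For two different summands this is clear. For opposite signs in one summand, note that $p+p'$ has norm at least $1$ and has nonzero kernel, because $\dim K\geq3$.

These sets are therefore the connected components of the set described in Lemma \ref{lma:rankone}, and $\Theta$ maps them onto the corresponding components for $N$. We obtain a bijection $\BB(K)\longmapsto\BB(K')$ between the summands of $M_{at}$ and $N_{at}$, together with signs $s_K$ and bijections $\tau_K:P(K)\longrightarrow P(K')$, such that $\Theta(\dot p)$ is the class of $s_K\tau_K(p)$.

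For $p,p'\in P(K)$, the spectral radius of $\ad(\dot p-\dot p')$ is $2(1-\Tr(pp'))^{1/2}$. Since $\Theta$ preserves this number, $\Tr(\tau_K(p)\tau_K(p'))=\Tr(pp')$. By Wigner's theorem \cite{Bar}, a bijection with this property has the form $\tau_K(p)=U_KpU_K^{-1}$ for a unitary or antiunitary operator $U_K:K\longrightarrow K'$.

Put $\theta_K:=\Ad U_K$. For skew-adjoint $k\in\BB(K)$ of finite rank, linearity shows that $\Theta(\dot k)$ is the class of $\pm\theta_K(k)$, with a sign that does not depend on $k$. Both $\Theta$ and $\theta_K$ preserve brackets, and some of these brackets are not central. So the sign is $+$. By weak$^*$-continuity, $\Theta(\dot k)$ is the class of $\theta_K(k)$ for all $k\in\fu(\BB(K))$.

Finally, let $h\in\fu(M)$ and let $h'\in\fu(N)$ represent $\Theta(\dot h)$. Applying $\Theta$ to $[h,k]$, we see that $[h'_{K'}-\theta_K(h_K),\theta_K(k)]$ is a scalar for every $k\in\fu(\BB(K))$. By \eqref{eq:ker}, $h'_{K'}-\theta_K(h_K)$ is a scalar. Thus $\theta:=\prod_K\theta_K$ is as required.
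\end{proof}

\subsection{The reconstruction theorem}

\begin{thm}\label{thm:main}
Let $A$ and $B$ be $\Ca$-algebras with no small representations, and let $\psi:G\longrightarrow H$ be a group isomorphism between ample subgroups of $\Aut(A)$ and $\Aut(B)$. Assume (I) or (S). Then there is a unique real isomorphism $\theta:A\longrightarrow B$ such that $\psi(\alpha)=\theta\alpha\theta^{-1}$ for all $\alpha\in G$.
\end{thm}

\begin{proof}
Regard $A$ and $B$ as subalgebras of $M_{at}$ and $N_{at}$, and take $\theta$ from Proposition \ref{prop:atomic}. By Proposition \ref{prop:bidual},
\begin{equation}\label{eq:impl}
\Phi(\ad h)=(\ad\theta(h))\vert_B\quad(h\in\fu(A)),\qquad \Phi^{-1}(\ad k)=(\ad\theta^{-1}(k))\vert_A\quad(k\in\fu(B)).
\end{equation}
Let $h\in\fu(A)$ and $h'\in\fa$, say $\Phi(\ad h')=\ad k$ with $k\in\fu(B)$. Then $\theta(h')-k$ commutes with $B$, so it is central in $N_{at}$. Hence
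\[
\theta([h,h'])=[\theta(h),k]=\Phi(\ad h)(k)\in B.
\]
By continuity, $\theta([h,h'])\in B$ for all $h'\in\overline{\fa}$. Lemma \ref{lma:dense} and Lemma \ref{lma:comm}(iii) now give $\theta(A)\subseteq B$. By symmetry, $\theta(A)=B$.

We next record a consequence of Lemma \ref{lma:comm}(iii). Suppose that real isomorphisms $\theta_1,\theta_2:A\longrightarrow B$ satisfy $\ad\theta_1(h)=\ad\theta_2(h)$ for all $h\in\fu(A)$. Then they agree on $[\fu(A),\fu(A)]$, and so they are equal.

For $\alpha\in G$ and $h\in\fu(A)$, equations \eqref{eq:equiv} and \eqref{eq:impl} give $\ad\theta(\alpha(h))=\ad\psi(\alpha)(\theta(h))$. Thus $\theta\alpha=\psi(\alpha)\theta$. If $\theta_1$ also implements $\psi$, then differentiating $\psi(\Ad e^{th})$ gives $\ad\theta_1(h)=\ad\theta(h)$. Thus $\theta_1=\theta$.
\end{proof}

\section{The unitary group and existing invariants}\label{sec:rel}

\subsection{Proofs of the main results}

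\begin{proof}[Proof of Theorem \ref{thm:A}]
A unitary that commutes with $e^{h}$ for every $h\in\fu(A)$ commutes with $A$. So the center of $\UU(A)$ is the kernel of $\Ad:\UU(A)\longrightarrow\Aut(A)$, and similarly for $B$. Hence $\varphi$ induces an isomorphism $\psi:\Ad\UU(A)\longrightarrow\Ad\UU(B)$ of ample groups, and (I) holds.

By Theorem \ref{thm:main}, there is a unique real isomorphism $\theta$ with $\Ad\varphi(u)=\Ad\theta(u)$ for all $u$. This equality says that $\chi(u):=\varphi(u)\theta(u)^*$ is central, and then $\chi$ is multiplicative. The argument for $\UU_0$ is identical. The last assertion follows from \ref{prg:real}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The groups in the statement are ample and (S) holds. Apply Theorem \ref{thm:main} and \ref{prg:real}.
\end{proof}

\subsection{Recovering other invariants}
The opposite algebra cannot be removed from Theorem \ref{thm:A}, since there are simple separable $\Ca$-algebras that are not isomorphic to their opposites \cite{Phi}. However, the usual invariants do not see this ambiguity.

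\begin{cor}
Let $A$ and $B$ be infinite-dimensional simple unital $\Ca$-algebras. Suppose that $\UU(A)\simeq\UU(B)$ or $\Aut(A)\simeq\Aut(B)$ as abstract groups.

(i) The algebras have isomorphic Elliott invariants and isomorphic Cuntz semigroups. If $A$ has stable rank one, then so does $B$, and their unitary Cuntz semigroups $\Cu_1(A)$ and $\Cu_1(B)$ are isomorphic.

(ii) If $A$ and $B$ are separable, have finite nuclear dimension and satisfy the UCT, then $A\simeq B$.
\end{cor}

\begin{proof}
We have a linear or conjugate-linear $^*$-isomorphism $A\longrightarrow B$. It extends entrywise to the stabilizations and to their unitizations. It preserves invertibility, positivity, Cuntz subequivalence, projections, unitaries and standard maps. It also identifies the tracial states, viewed as functions on self-adjoint elements. This proves (i). Part (ii) follows from (i), since the Elliott invariant classifies the algebras in question \cite[Corollary D]{TWW}.
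\end{proof}

In particular, the continuity assumption in the result of \cite{ABG} on AH algebras is unnecessary.

\subsection{The role of the hypotheses}

\begin{exa}
The groups $\UU(\C)$ and $\UU(C([0,1]))$ are divisible abelian groups with the cardinality of the continuum and with torsion subgroup $\mathbb{Q}/\mathbb{Z}$. So they are isomorphic, and Theorem \ref{thm:A} fails in the presence of characters.
\end{exa}

\begin{exa}
Two-dimensional representations must be excluded too. Let
\[
A:=\{(f,g)\in C([0,1],M_2\otimes M_2)^{\oplus2}\mid f(0)=g(0)\in M_2\otimes1\}.
\]
Its irreducible representations have dimension two or four, and it has no nontrivial central projections. With $J$ as in the proof of Theorem \ref{thm:norm}, put $\tau(x):=(J\otimes1)\overline{x}(J\otimes1)^*$. For a unitary $a\in M_2$, we have $\tau(a\otimes1)=\det(a)^{-1}a\otimes1$. Therefore
\[
\varphi(f,g):=(f,\det(a)\,\tau\circ g),\qquad\text{where }f(0)=a\otimes1,
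\]
defines an automorphism of $\UU(A)$ of order two.

Suppose that $\varphi=\chi\theta$ as in Theorem \ref{thm:A}. Then $\theta$ and $\varphi$ agree on group commutators. We differentiate and apply Lemma \ref{lma:comm}(iii) to the two copies of $C_0((0,1],M_4)$ in $A$. This shows that $\theta$ is the identity on the first copy and is given by $\tau$ on the second. So $\theta$ is neither linear nor conjugate-linear, which contradicts \ref{prg:real}.
\end{exa}

\begin{exa}
The compact operators and the bounded operators on $\ell^2$ have the same automorphism group, and neither algebra has small representations. Thus simplicity cannot be dropped from Theorem \ref{thm:B}.
\end{exa}

\end{document}
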